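\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\co}{\colon}
\newcommand{\diam}{\operatorname{diam}}

\title{Entropy, Riemann surfaces, and the least dilatation in a conjugacy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The topological entropy of a $C^\infty$ diffeomorphism of a closed surface is shown to be the infimum of $\frac12\log K$ over the quasiconformal homeomorphisms topologically conjugate to it, where $K$ is the dilatation. In particular, the entropy vanishes exactly when the diffeomorphism can be made as nearly conformal as desired. The complex structures are obtained by embedding the surface in Hilbert space so that the dynamics becomes linear, and proving that about every point the embedded surface has quadratic area at half of all scales. A H\"older modulus of continuity is found for the conjugacy. An example shows that no finite degree of smoothness is sufficient.
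\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with an extremal problem: given a diffeomorphism $f$ of a closed surface $S$, how nearly conformal can $f$ be made by a choice of complex structure on~$S$? In the classical version, solved by Bers~\cite{Bers}, $f$ may also be changed by an isotopy. For a pseudo-Anosov class the least dilatation is then $\lambda^2$, where $\log\lambda$ is the least entropy in the class. Here no isotopy is allowed, so the complex structure has to accommodate all of the dynamics of~$f$, including its wandering points, elliptic islands and homoclinic tangencies. In return, the structure need only be compatible with the topology of~$S$. The infimum in this problem is determined for every $C^\infty$ diffeomorphism.

\medskip
Surfaces are taken to be connected and oriented, and homeomorphisms to preserve orientation. Topological entropy is denoted $h$, and maximal quasiconformal dilatation is denoted~$K$. The main results are as follows.

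\bigskip
\noindent\textbf{Entropy--Dilatation Theorem (Theorem~\ref{thm:main})}\,\,
\emph{If $f$ is a $C^\infty$ diffeomorphism of a closed surface~$S$, then
\[h(f)=\inf_H\ \tfrac12\log K(H\circ f\circ H^{-1}),\]
where $H$ ranges over the homeomorphisms from $S$ to Riemann surfaces. In particular, $h(f)=0$ if and only if $f$ is topologically conjugate to a $(1+\veps)$-quasiconformal map for every $\veps>0$.}

\bigskip
\noindent\textbf{Conformal Structure Theorem (Theorem~\ref{thm:conformal})}\,\,
\emph{For each $\theta>h(f)$ there is a H\"older continuous conjugacy, preserving sets of zero area, from $f$ to a quasiconformal map which stretches and contracts by at most $e^\theta$ in a measurable conformal metric of finite area.}

\bigskip
The conjugacy cannot in general be smooth, or even quasiconformal. Such a conjugacy preserves the exponential growth rate of $K(f^n)$, which is at least the difference between the two Lyapunov exponents of any periodic orbit; and a horseshoe of entropy $\log2$ can have exponents as large as desired.

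The complex structure is instead taken from the \emph{orbit surface} of~$f$, which is the image of $S$ in Hilbert space under the map $x\mapsto(e^{-\theta|k|}f^k(x))_{k\in\Z}$. On this surface $f$ acts as a weighted shift, and Yomdin's theorem shows that its area is finite. Finite area does not suffice for uniformization, since a point may open up into a hole. Yomdin's estimates bound the area of a ball of radius $\rho$ only by $\rho^{2-o(1)}$, which does not exclude this. The central step is to remove the loss at sufficiently many scales.

\bigskip
\noindent\textbf{Area Density Theorem (Theorem~\ref{thm:density})}\,\,
\emph{About every point of the orbit surface, the ball of radius $\rho$ has area at most $C\rho^2$ for at least half of the radii $\rho$ in a geometric progression.}

\bigskip
The motivation comes from one-dimensional dynamics. Milnor and Thurston~\cite{MT} showed that a piecewise monotone interval map of entropy $h>0$ has a quotient of constant slope~$e^h$. There is a companion statement about conjugacy: the infimum of the Lipschitz constants of the conjugates of the map is~$e^h$. Bobok and Roth~\cite{BR} prove this for piecewise monotone and for $C^\infty$ interval maps. The Entropy--Dilatation Theorem is the two-dimensional form of the companion statement.

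De Carvalho and Hall~\cite{origami}, following a question of Sullivan, proposed to reach a two-dimensional Milnor--Thurston theorem through complex analysis. The pseudo-Anosov representatives of $f$ relative to larger and larger finite invariant sets should converge to a quasiconformal model whose geometry is dictated by the dynamics. They carried this out for one sequence arising from Smale's horseshoe, and in~\cite{ugpa} they constructed complex structures for a countable family of models. Whether the more general models of~\cite{BCH} have complex structures is posed there as a question. Topological quotients, without complex structures, are available in much greater generality: see de Carvalho and Paternain~\cite{dCP}, Crovisier and Pujals~\cite{CP}, and the recent work~\cite{CRRU,GT} on pseudo-Anosov isotopy classes. The theorems above provide complex structures for all $C^\infty$ diffeomorphisms, with no hypothesis of hyperbolicity or transitivity and without collapsing anything. In Sullivan's setting it is also possible to let $\theta$ decrease to~$h(f)$.

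\bigskip
\noindent\textbf{Passage to the limit (Theorem~\ref{thm:limit})}\,\,
\emph{If the entropy of $f$ is approached by that of its pseudo-Anosov representatives relative to an increasing sequence of finite invariant sets, then conjugates of $f$ converge uniformly to a quasiconformal map with entropy $h(f)$ and dilatation exactly $e^{2h(f)}$.}

\bigskip
It is not claimed that this limit is a quotient of~$f$, nor that the pseudo-Anosov representatives themselves converge. The infimum in the Entropy--Dilatation Theorem need not be attained, as a Dehn twist shows.

Several of the methods have antecedents. The bound on entropy adapts Gromov's estimate of the volume of a graph~\cite{Gr2}; a bound with a larger constant, for quasiregular maps in any dimension, is in~\cite{KOPS}. The count of good scales is analogous to the argument of Przytycki and Rohde~\cite{PR} for rational maps, with a determinant replacing their estimate on returns to critical points. Quadratic area at \emph{all} scales is Rajala's sufficient condition for uniformizing a metric surface~\cite{Rajala}. Uniformization by approximation is used by Ntalampekos and Romney~\cite{NR}, and the idea that some of the scales at each point can suffice goes back to Heinonen and Koskela~\cite{HK}.

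\medskip
Section~\ref{sec:background} collects the results from function theory and semi-algebraic geometry which are needed. In Section~\ref{sec:lower} entropy is bounded in terms of dilatation. Orbit surfaces are introduced in Section~\ref{sec:orbit}, the area of their balls is estimated in Section~\ref{sec:density}, and they are uniformized in Section~\ref{sec:conformal}. Section~\ref{sec:applications} contains the passage to the limit, and an example showing that the main theorem is false for $C^r$ diffeomorphisms for every finite~$r$.

\section{Background}
\label{sec:background}

\subsection{Geometric function theory}

\begin{notation}
If $u$ maps a plane domain to a Euclidean or Hilbert space, then $|Du|$ is the Hilbert--Schmidt norm of its derivative, $J(u)=|\partial_1u\wedge\partial_2u|$ is its Jacobian, and $\cE(u)=\int|Du|^2$ is its energy. Thus $2J(u)\le|Du|^2$, with equality exactly when $Du$ is conformal (possibly zero). Energy is conformally invariant, and so is defined on any Riemann surface. The pseudo-hyperbolic distance in the unit disk $\D$ is written $[\zeta,\zeta']=|\zeta-\zeta'|/|1-\bar\zeta\zeta'|$.
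\end{notation}

The following standard facts can be found in~\cite{AIM,HeK,LV}.

\begin{thm}\label{thm:facts}\mbox{}
\begin{enumerate}[a)]
\item A $K$-quasiconformal map $F$ preserves null sets and satisfies the change of variables formula. If $v\in W^{1,2}$, then $v\circ F\in W^{1,2}$, the chain rule holds almost everywhere, and $\cE(v\circ F)\le K\cE(v)$. A homeomorphism which is a locally uniform limit of $K$-quasiconformal maps is $K$-quasiconformal.
\item \textup{(Gr\"otzsch)} If $v$ is Lipschitz, has compact support in~$\D$, and equals $1$ on a continuum containing $\zeta$ and~$\zeta'$, then $[\zeta,\zeta']\le4\exp(-2\pi/\cE(v))$.
\item \textup{(Courant--Lebesgue)} A family of embeddings of $\D$ in the plane with bounded energy is equicontinuous on compact sets.
\item \textup{(Reshetnyak)} A homeomorphism of class $W^{1,2}_{\mathrm{loc}}$ between plane domains sends null sets to null sets, and so satisfies the change of variables formula.
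\end{enumerate}
\end{thm}

\subsection{Reparameterization theorems}

The norm $\|\cdot\|_{C^r}$ is the maximum of the supremum norms of the derivatives of orders $0,\dots,r$. A semi-algebraic set has \emph{complexity at most~$\beta$} if the ambient dimension, and the number and degrees of the polynomials defining it, are at most~$\beta$. The first theorem below is due to Yomdin and Gromov~\cite{Gr1}; complete proofs are in~\cite{Burguet,PW}.

\begin{thm}[Algebraic lemma]\label{thm:algebraic}
Given $r$ and $\beta$, there is $C$ with the following property. Every compact semi-algebraic subset $Y$ of a unit ball, of dimension at most~$2$ and complexity at most~$\beta$, is the union of the images of at most $C$ maps $[0,1]^2\to Y$ of $C^r$ norm at most~$C$.
\end{thm}

\begin{thm}[Yomdin~\cite{Yomdin,Gr1}]\label{thm:yomdin}
Let $f$ be a $C^\infty$ self-map of a closed submanifold $S\subset\R^d$, and let $\theta'>h(f)$. For every sufficiently large $r$ and every $C_0$ there is $C$ with the following property. If $\sigma\co[0,1]^2\to S$ satisfies $\|\sigma\|_{C^r}\le C_0$ and $i\ge0$, then $[0,1]^2$ is covered by the images of at most $Ce^{\theta'i}$ maps $\omega\co[0,1]^2\to[0,1]^2$ such that
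\[\|\omega\|_{C^r}\le C\qquad\text{and}\qquad\|f^i\circ\sigma\circ\omega\|_{C^r}\le C.\]
\end{thm}

(The bound on $\omega$ itself is obtained by applying the reparameterization theorem to $f\times\mathrm{id}$ and the graph of~$\sigma$.)

\section{Dilatation as a bound for entropy}
\label{sec:lower}

\begin{thm}\label{thm:lower}
Every $K$-quasiconformal homeomorphism $F$ of a closed Riemann surface $X$ satisfies $h(F)\le\frac12\log K$.
\end{thm}

\begin{proof}
Regard $X$ as a smooth submanifold of~$\R^d$. Fix $n$, and let $U=(F^k)_{|k|\le n}$. Then $\cE(U)\le C(2n+1)K^n$ by Theorem~\ref{thm:facts}a). For $x\in X$ put
\[v_x(y)=\max_{|k|\le n}|F^k(y)-F^k(x)|,\]
so that $v_x\in W^{1,2}$ and $|Dv_x|\le|DU|$. It will be shown that, for small $\veps>0$,
\begin{equation}\label{eq:bowen}
\int_{\{v_x<2\veps\}}|DU|^2\ge c\veps^2,
\end{equation}
with $c>0$ independent of $x$ and~$n$.

Follow a path from $x$ until $v_x$ first equals~$\veps$, and let $k$ realize the maximum at the endpoint. The image $\alpha$ of this path under $F^k$ has diameter at least~$\veps$. In one of a finite collection of smooth bi-Lipschitz charts about $F^k(x)$, there is therefore a coordinate $\xi$ whose values on $\alpha$ fill an interval of length~$c\veps$.

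The function $v=v_x\circ F^{-k}$ is at most $\veps$ on~$\alpha$, and is at least the distance to $F^k(x)$ everywhere. So on each line $\xi=\mathrm{const}$ which meets $\alpha$, it rises from $\veps$ to $2\veps$ within the chart. It is absolutely continuous on almost every such line, and Fubini's theorem gives
\[c\veps^2\le\int_{\{v<2\veps\}}|d\xi\wedge dv|=\int_{\{v_x<2\veps\}}|d(\xi\circ F^k)\wedge dv_x|\le C\int_{\{v_x<2\veps\}}|DU|^2.\]
This is~(\ref{eq:bowen}).

If the orbit segments $(F^k(x))_{|k|\le n}$ of several points are $4\veps$-separated, then the sets $\{v_x<2\veps\}$ are disjoint. There are therefore at most $C(2n+1)K^n/\veps^2$ such points. The segments have length $2n+1$, so $2h(F)\le\log K$.
\end{proof}

\section{Orbit surfaces}
\label{sec:orbit}

In this section and the next two, $f$ is a $C^\infty$ diffeomorphism of a closed surface $S\subset\R^d$, and $\theta>h(f)$. Fix $\theta'\in(h(f),\theta)$, and an $r\ge1$ for which Theorem~\ref{thm:yomdin} applies to both $f$ and~$f^{-1}$. The letters $C$ and $c$ stand for positive constants which may change from line to line and, unless otherwise stated, depend only on these data.

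\begin{defns}[Orbit surface, area]
Let $w_k=e^{-\theta|k|}$, and define $\Phi\co S\to\ell^2(\Z;\R^d)$ by
\[\Phi(x)=\big(w_kf^k(x)\big)_{k\in\Z}.\]
The image of $\Phi$ is the \emph{orbit surface}. Replacing the coordinates with $|k|>N$ by zero gives a smooth embedding $\Phi_N$, which induces a Riemannian metric $g_N$ and an area measure $A_N$ on~$S$. These increase with~$N$. The \emph{area} is the Borel measure $A=\sup_NA_N$.
\end{defns}

\begin{lem}\label{lem:basic}\mbox{}
\begin{enumerate}[a)]
\item $\|\Phi-\Phi_N\|\le Ce^{-\theta N}$, and there is $\gamma>0$ such that
\[|x-y|\le\|\Phi(x)-\Phi(y)\|\le C|x-y|^\gamma.\]
\item $\Phi\circ f=\Lambda\circ\Phi$, where $\Lambda$ is linear and $e^{-\theta}\|\xi\|\le\|\Lambda\xi\|\le e^\theta\|\xi\|$.
\item $C^{-1}g_N\le f^*g_N\le Cg_N$ for all~$N$.
\item Every sufficiently small closed topological disk $B\subset S$ satisfies
\[(\diam\Phi(B))^2\le C\sum_kw_k^2\,(\diam f^k(\partial B))^2.\]
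\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell>1$ be a Lipschitz constant for $f$ and~$f^{-1}$. In~a) only the H\"older bound needs comment. It follows from $\|\Phi(x)-\Phi(y)\|\le C\ell^N|x-y|+Ce^{-\theta N}$ on choosing $N$ to balance the two terms. For~b), take $(\Lambda\xi)_k=(w_k/w_{k+1})\xi_{k+1}$.

For~c), write $f^*g_N=\sum_{|k|\le N}w_k^2(f^{k+1})^*g_0$. The term with $k=N$ is at most $\ell^2g_N$, and the sum of the others is at most $e^{2\theta}g_N$. The same argument applies to~$f^{-1}$.

For~d), choose $\delta>0$ such that every closed disk in $S$ of diameter at most $2\ell\delta$ has at most twice the diameter of its boundary. Suppose that $\diam B\le\delta$, and let $m\le\infty$ be the first $k\ge0$ with $\diam f^k(\partial B)>\delta$. By induction, for $0\le k\le m$ the disk $f^k(B)$ has diameter at most $2\ell\delta$, and hence at most $2\diam f^k(\partial B)$. If $m$ is finite, the coordinates with $k>m$ contribute at most $Cw_m^2\le Cw_m^2(\diam f^m(\partial B))^2$ to the left hand side. Negative $k$ are treated in the same way.
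\end{proof}

\begin{defn}[Patch]
An \emph{$(m,C_0)$-patch} is a $C^r$ map $\sigma\co[0,1]^2\to S$ such that
\[|D(\Phi_m\circ\sigma)|\le C_0w_m\qquad\text{and}\qquad\|f^{\pm m}\circ\sigma\|_{C^r}\le C_0.\]
\end{defn}

The next lemma is the only place in which the inequality $\theta>h(f)$ is used.

\begin{lem}\label{lem:patch}
The image of an $(m,C_0)$-patch has area at most $Cw_m^2$, where $C$ depends also on~$C_0$. In particular, $A(S)<\infty$.
\end{lem}

\begin{proof}
Put $\Psi_0=w_m^{-1}\Phi_m\circ\sigma$, and put $\Psi_{\pm i}=f^{\pm i}\circ f^{\pm m}\circ\sigma$ for $i>0$. After a regrouping of coordinates, $\Phi\circ\sigma=w_m(w_i\Psi_i)_{i\in\Z}$. The square of a Jacobian is the sum of the squares of the $2\times2$ minors, so for every $N$
\[J(\Phi_N\circ\sigma)\le w_m^2\sum_{i,j\in\Z}w_iw_j\,J(\Psi_i,\Psi_j).\]

Fix $i$ and~$j$. By Theorem~\ref{thm:yomdin}, the square is covered by at most $Ce^{\theta'|i|}$ maps $\omega$ for which $\Psi_i\circ\omega$ has bounded derivative (if $i=0$, take the identity). The maps $\omega$ and $f^{\pm m}\circ\sigma\circ\omega$ have bounded $C^r$ norm. A second application therefore gives, for each~$\omega$, at most $Ce^{\theta'|j|}$ maps $\omega'$ for which $\Psi_j\circ\omega\circ\omega'$ has bounded derivative, as does $\Psi_i\circ\omega\circ\omega'$. By the area formula,
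\[\int J(\Psi_i,\Psi_j)\le Ce^{\theta'(|i|+|j|)}.\]
Since $\theta'<\theta$, summation gives $\int J(\Phi_N\circ\sigma)\le Cw_m^2$, uniformly in~$N$. Finally, $S$ is covered by finitely many patches with $m=0$.
\end{proof}

\section{The area of balls in orbit surfaces}
\label{sec:density}

\subsection{Statement of results}

For a small constant $\eta>0$, to be fixed below, write
\[T_n(x)=\{y\in S:\ \|\Phi(y)-\Phi(x)\|\le\eta e^{-\theta n}\}.\]

\begin{thm}\label{thm:density}
There is a constant $C$ such that, for every $x\in S$ and every $N\ge1$, at least half of the integers $0\le n<N$ satisfy
\[A(T_n(x))\le Ce^{-2\theta n}.\]
\end{thm}

The idea of the proof is to cover $T_n(x)$ by a bounded number of patches. The usual induction on time loses a constant factor at each of an unbounded number of steps, so the whole orbit segment is treated at once. After rescaling, the orbits of points of $T_n(x)$ solve a linear difference equation with a small nonlinear term. Near tangencies along the orbit of~$x$, the linear equation has resonances, which amplify this term. It is shown in Section~\ref{subsec:resonances} that the average number of resonances is bounded. When there are boundedly many, all of the orbits lie very close to a linear space of bounded dimension (Section~\ref{subsec:linear}), and a single application of the algebraic lemma produces the patches (Section~\ref{subsec:proof-density}).

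\subsection{Rescaled orbits}

Fix $x\in S$; all constants will be independent of $x$ and of~$n$. Let $G=f\times f^{-1}$, acting on $S\times S$, and let $p_k=G^k(x,x)$ for $k\ge0$. Identify the tangent space at each $p_k$ isometrically with~$\R^4$, and let $\Delta\subset\R^4$ be the tangent plane to the diagonal at~$p_0$. There are $\delta_0\in(0,1)$ and smooth maps $G_k\co\R^4\to\R^4$, with derivatives of each order uniformly bounded, such that
\[G_k=\exp_{p_{k+1}}^{-1}\circ\,G\circ\exp_{p_k}\]
on the ball of radius~$\delta_0$.

Given $n$, put $\rho_k=e^{-\theta(n-k)}$ for $0\le k\le n$. For sequences in $\R^4$ indexed by $0\le k\le n$, or by $0\le k<n$, define norms
\[\|z\|_t^2=\sum_k\rho_k^{-2t}|z_k|^2\qquad(t\ge0).\]
They increase with~$t$. Note that $w_k\rho_k=e^{-\theta n}$, and that $\sum_k\rho_k^{\,t}$ is bounded independently of $n$ for each $t>0$.

Fix $\eta$ so small that the orbit of every $y\in T_n(x)$ can be written
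\[G^k(y,y)=\exp_{p_k}(\rho_kz_k)\quad(0\le k\le n),\qquad\text{with }\|z\|_0\le\delta_0.\]
The sequence $z$ is called a \emph{rescaled orbit}. It satisfies $z_0\in\Delta$ and
\begin{equation}\label{eq:orbit}
z_{k+1}=B_kz_k+R_k(z_k),
\end{equation}
where $B_k=e^{-\theta}DG_k(0)$ and $R_k(\zeta)=\rho_{k+1}^{-1}G_k(\rho_k\zeta)-B_k\zeta$. The matrices $B_k$ do not depend on~$n$. Let $b$ be a uniform bound for their norms, and fix an integer $s\ge1$ with
\begin{equation}\label{eq:s}
e^{s\theta}\ge b+2.
\end{equation}
Let $P_k$ be the Taylor polynomial of $R_k$ at $0$ of degree $s+1$. For $j\ge2$ the $j$th derivative of $R_k$ is $O(\rho_k^{j-1})$. Hence, on any fixed bounded set,
\begin{equation}\label{eq:taylor}
\|R_k\|_{C^{r+1}}\le C\rho_k\qquad\text{and}\qquad\|R_k-P_k\|_{C^r}\le C\rho_k^{s+1}.
\end{equation}

Write $(Lz)_k=z_{k+1}-B_kz_k$, $R(z)_k=R_k(z_k)$ and $P(z)_k=P_k(z_k)$ for $0\le k<n$. The linear map $L$ is onto and has a $4$-dimensional kernel, and~(\ref{eq:orbit}) reads $Lz=R(z)$.

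\subsection{Counting resonances}
\label{subsec:resonances}

\begin{lem}\label{lem:count}
For each $t\ge0$ and each $n$ there is a linear space $W_t(n)$ of sequences such that
\begin{equation}\label{eq:apriori}
\min_{w\in W_t(n)}\|z-w\|_t\le\|Lz\|_{t+1/2}\qquad\text{for every sequence }z,
\end{equation}
and such that $\sum_{n<N}\dim W_t(n)\le CN$ for every~$N$.
\end{lem}

\begin{proof}
Put $\tilde z_k=\rho_k^{-t}z_k$ and $(\tilde L\tilde z)_k=\tilde z_{k+1}-e^{-t\theta}B_k\tilde z_k$. Let $\Pi_n$ be the diagonal $4n\times4n$ matrix with blocks $\rho_kI$, $0\le k<n$. In Euclidean norms,
\[\|z\|_t=|\tilde z|\qquad\text{and}\qquad\|Lz\|_{t+1/2}=e^{t\theta}\,|\Pi_n^{-1/2}\tilde L\tilde z|.\]
So~(\ref{eq:apriori}) holds if $W_t(n)$ corresponds to the span of the eigenvectors of $\tilde L^*\Pi_n^{-1}\tilde L$ with eigenvalue less than~$1$. Let $M_n=\tilde L\tilde L^*$, and let $\mu_1,\dots,\mu_{4n}$ be the eigenvalues of $\Pi_n^{-1/2}M_n\Pi_n^{-1/2}$. Then $\dim W_t(n)=4+j(n)$, where $j(n)$ is the number of the $\mu_i$ which are less than~$1$.

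Set $E_n=\log\det(M_n+\Pi_n)$ and $E_0=0$. Deleting the first four columns of $\tilde L$ leaves a unipotent matrix, so $\det M_n\ge1$ by the Cauchy--Binet formula. Hence $E_n\ge0$.

The leading $4n\times4n$ block of $M_{n+1}+\Pi_{n+1}$ is $M_n+e^{-\theta}\Pi_n$, and its last $4\times4$ block has norm at most $2+b^2$. The determinant of a positive definite matrix is at most the product of the determinants of two complementary diagonal blocks (Fischer's inequality). Therefore
\begin{align*}
E_{n+1}-E_n&\le4\log(2+b^2)+\sum_i\log\frac{\mu_i+e^{-\theta}}{\mu_i+1}\\
&\le4\log(2+b^2)-j(n)\log\frac{2}{1+e^{-\theta}}.
\end{align*}
Sum over $n<N$ and use $E_N\ge0$.
\end{proof}

By Lemma~\ref{lem:count} and Markov's inequality there is a constant $C_*$ such that, for every $x$ and~$N$, at least half of the integers $0\le n<N$ satisfy
\[\dim W_t(n)\le C_*\qquad\text{for all }t\in\{\tfrac12,1,\tfrac32,\dots,s\}.\]
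Integers $n$ with this property will be called \emph{good} for~$x$.

\subsection{Approximation by a linear space}
\label{subsec:linear}

\begin{lem}\label{lem:linear}
If $n$ is good, there is a linear space $V$ of sequences, of dimension at most~$C$, such that every rescaled orbit can be written $z=v+e$ with $v\in V$, $e_0=0$, and $\|e\|_s\le C$.
\end{lem}

\begin{proof}
It is shown by induction on $t\in\{0,\frac12,\dots,s\}$ that there is a space $V_t$ of bounded dimension such that every rescaled orbit is of the form $z=v+e$, with $v\in V_t$ and $\|e\|_t\le C$. For $t=0$ take $V_0=\{0\}$.

Suppose that this holds for some $t<s$. Then $\|v\|_0\le C$, and by~(\ref{eq:taylor})
\[|R_k(z_k)-P_k(v_k)|\le C\rho_k|e_k|+C\rho_k^{s+1}.\]
Since $Lz=R(z)$ and $s-t\ge\frac12$, it follows that
\[\|Lz-P(v)\|_{t+1}\le C.\]
The restriction of $P$ to $V_t$ is a polynomial map of degree at most $s+1$. Its values lie in the span $Z$ of its vector coefficients, which has dimension at most $\binom{\dim V_t+s+1}{s+1}$. Choose $v'\in L^{-1}(Z)$ with $Lv'=P(v)$, and apply~(\ref{eq:apriori}) to $z-v'$ with exponent $t+\frac12$. This shows that $z$ is within bounded $\|\cdot\|_{t+1/2}$-distance of
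\[V_{t+1/2}:=L^{-1}(Z)+W_{t+1/2}(n).\]
This space has bounded dimension because $n$ is good, and the induction is complete.

Finally, let $V$ be the sum of $V_s$ and the space of sequences supported at $k=0$, and transfer $e_0$ to~$v$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:density}}
\label{subsec:proof-density}

\begin{lem}\label{lem:cover}
There is a constant $n_0$ such that, if $n\ge n_0$ is good for~$x$, then $T_n(x)$ is covered by the images of at most $C$ maps, each of which is an $(n-n_0,C)$-patch.
\end{lem}

\begin{proof}
For $v$ in the space $V$ of Lemma~\ref{lem:linear}, let $\kappa(v)=Lv-P(v)$. This is a polynomial map, with values in a space $V'$ of bounded dimension. Give $V$ the Euclidean norm $\|\cdot\|_0$ and $V'$ the Euclidean norm $\|\cdot\|_s$.

If $z=v+e$ is a rescaled orbit, then $\kappa(v)=R(z)-P(v)-Le$, and so $\|\kappa(v)\|_s\le C$. Thus, for a suitable constant~$C$, the pair $(v,\kappa(v))$ belongs to
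\[Y=\{(v,\kappa(v)):\ v\in V,\ v_0\in\Delta,\ \|v\|_0\le C,\ \|\kappa(v)\|_s\le C\}.\]
In orthonormal coordinates on $V\oplus V'$, this is a compact semi-algebraic set of bounded size and complexity. Its image under the projection $(v,\kappa)\mapsto v_0\in\Delta$ contains the initial term $z_0$ of every rescaled orbit.

Select the lexicographically least point of each fiber of the projection. The closure $Y'$ of the set of selected points is a subset of~$Y$ of dimension at most~$2$, with the same projection. It is semi-algebraic of bounded complexity, by the Tarski--Seidenberg theorem. By Theorem~\ref{thm:algebraic}, $Y'$ is covered by boundedly many maps $\tau\mapsto(v(\tau),\kappa(\tau))$, defined on $[0,1]^2$, of bounded $C^r$ norm. For each of them,
\begin{equation}\label{eq:chart}
\sum_k|Dv_k|^2\le C,\qquad\|v_k\|_{C^r}\le C,\qquad\|\kappa_k\|_{C^r}\le C\rho_k^s.
\end{equation}

Now let $z(\tau)$ be the solution of~(\ref{eq:orbit}) with $z_0(\tau)=v_0(\tau)$, and put $\veps_k=z_k-v_k$. Then $\veps_0=0$ and
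\[\veps_{k+1}=B_k\veps_k+\big(R_k(v_k+\veps_k)-R_k(v_k)\big)+(R_k-P_k)(v_k)-\kappa_k.\]
The second term is $\int_0^1DR_k(v_k+t\veps_k)\,\veps_k\,dt$. By (\ref{eq:taylor}) and~(\ref{eq:chart}), there is therefore a constant $C_1$ such that
\[\|\veps_{k+1}\|_{C^r}\le(b+C_1\rho_k)\|\veps_k\|_{C^r}+C_1\rho_k^s\qquad\text{whenever }\|\veps_k\|_{C^r}\le1.\]
Choose $n_0$ with $C_1e^{-\theta n_0}\le1$, and put $m=n-n_0$. Since $(b+2)\rho_k^s\le\rho_{k+1}^s$ by~(\ref{eq:s}), induction gives
\[\|\veps_k\|_{C^r}\le C_1\rho_k^s\le1\qquad(0\le k\le m).\]
Consequently
\begin{equation}\label{eq:true}
\sum_{k\le m}|Dz_k|^2\le C\qquad\text{and}\qquad\|z_k\|_{C^r}\le C\quad(k\le m),
\end{equation}
with $C$ independent of~$n_0$. Increase $n_0$ so that $\rho_k|z_k|\le\delta_0$ for $k\le m$.

Define $\sigma\co[0,1]^2\to S$ by $(\sigma,\sigma)=\exp_{p_0}(\rho_0z_0)$, which is possible because $z_0\in\Delta$. Then $(f^k\circ\sigma,f^{-k}\circ\sigma)=\exp_{p_k}(\rho_kz_k)$ for $0\le k\le m$. Since $w_k\rho_k=e^{-\theta n}\le w_m$, (\ref{eq:true}) shows that $\sigma$ is an $(m,C)$-patch. The images of these patches cover $T_n(x)$, because the projection of $Y'$ contains the initial term of every rescaled orbit.
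\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The inequality holds for every good $n\ge n_0$ by Lemmas~\ref{lem:cover} and~\ref{lem:patch}. It holds for $n<n_0$ because $A(S)<\infty$.
\end{proof}

\section{The conformal structure on orbit surfaces}
\label{sec:conformal}

\subsection{Statement of results}

\begin{thm}\label{thm:conformal}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface~$S$, and let $\theta>h(f)$. There are a Riemann surface $X$ and a homeomorphism $H\co S\to X$ such that $F=H\circ f\circ H^{-1}$ is quasiconformal, with $K(F)\le e^{2\theta}$. Moreover:
\begin{enumerate}[a)]
\item $X$ carries a measurable conformal metric, of finite area and positive almost everywhere, in which both singular values of $DF$ lie in $[e^{-\theta},e^\theta]$ almost everywhere;
\item $H$ is H\"older continuous, $H^{-1}$ is of class $W^{1,2}$, and both preserve sets of zero area.
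\end{enumerate}
\end{thm}

Entropy is a conjugacy invariant, so Theorems~\ref{thm:lower} and~\ref{thm:conformal} together give the main result.

\begin{thm}\label{thm:main}
For every $C^\infty$ diffeomorphism $f$ of a closed surface, $h(f)$ is the infimum of $\frac12\log K(F)$ over all quasiconformal homeomorphisms $F$ of Riemann surfaces which are topologically conjugate to~$f$.\qed
\end{thm}

The structure $X$ is constructed as a limit of the conformal structures of the metrics~$g_N$. The dilatation of $f$ with respect to $g_N$ is bounded, but not by $e^{2\theta}$, because of the last term of the truncation. Theorem~\ref{thm:density} is used twice: to show that no point opens up in the limit, and to show that the effect of the truncation does not persist on a set of positive area in~$X$.

\subsection{Modulus of continuity}

Cover $S$ by finitely many open disks~$U$, each with smooth boundary and with closure contained in a smooth chart. For each of them, choose conformal isomorphisms $\vphi_N\co(U,g_N)\to\D$ which send a fixed base point to~$0$.

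\begin{lem}\label{lem:modcont}
There is $\alpha>0$ with the following property. For each compact $E\subset U$ there is $C_E$ such that, if $t>0$ is small enough and $N$ is large enough in terms of~$t$, then
\[[\vphi_N(x),\vphi_N(y)]\le C_Et^\alpha\qquad\text{whenever }x\in E\text{ and }|x-y|\le t.\]
\end{lem}

\begin{proof}
Put $r_n=\frac12\eta e^{-\theta n}$, and choose $n_1$ with $T_{n_1}(x)\subset U$ for all $x\in E$. By Lemma~\ref{lem:basic}a) there is an integer $n_2\ge c\log(1/t)-C$, depending only on~$t$, such that $\|\Phi-\Phi(x)\|\le r_{n_2}$ on the shortest geodesic from $x$ to~$y$. Let $N$ be so large that $\|\Phi-\Phi_N\|\le r_{n_2}/2$. The function $v=\|\Phi_N-\Phi_N(x)\|$ is $1$-Lipschitz for~$g_N$, and $\{v\le r_n\}\subset T_n(x)$ for $n\le n_2$.

There are $m\ge n_2/2-n_1$ integers $n\in[n_1,n_2)$ for which the inequality of Theorem~\ref{thm:density} holds. For each of them let $\chi_n$ be equal to $1$ where $v\le r_{n+1}$, equal to $0$ where $v\ge r_n$, and affine in $v$ in between. Its energy with respect to $g_N$ is at most
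\[\frac{A(T_n(x))}{(r_n-r_{n+1})^2}\le C.\]
The gradients of the $\chi_n$ are supported on essentially disjoint sets, so their mean has energy at most $C/m$. The mean has compact support in~$U$ and equals $1$ on the geodesic. By Theorem~\ref{thm:facts}b), $[\vphi_N(x),\vphi_N(y)]\le4e^{-cm}$, and the result follows.
\end{proof}

\subsection{The limiting atlas}

By Lemma~\ref{lem:modcont} the maps $\vphi_N$ are locally equicontinuous for the hyperbolic metric on~$\D$. Joining points to the base point by finite chains shows that they send each compact subset of $U$ into a fixed compact subset of~$\D$.

Let $\psi_N=\vphi_N^{-1}$. The maps $\Phi_N\circ\psi_N$ are conformal, so
\begin{equation}\label{eq:energy}
\int_E|D(\Phi_N\circ\psi_N)|^2=2A_N(\psi_N(E))\le2A(S)
\end{equation}
for every Borel set $E\subset\D$. Since $\psi_N$ is the coordinate of $\Phi_N\circ\psi_N$ with $k=0$, the $\psi_N$ have bounded energy. They are locally equicontinuous by Theorem~\ref{thm:facts}c).

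Pass to a subsequence along which, for every disk $U$ of the cover, $\vphi_N\to\vphi\co U\to\D$ and $\psi_N\to\psi\co\D\to\overline U$ locally uniformly. Then $\psi\circ\vphi=\mathrm{id}$. Hence $\vphi$ is a homeomorphism onto an open set $\Omega\subset\D$, with inverse $\psi|_\Omega$. The transition maps between these charts are locally uniform limits of holomorphic maps, so the charts define a Riemann surface $X$ with underlying space~$S$.

Let $H\co S\to X$ be the identity. It is H\"older continuous by Lemma~\ref{lem:modcont}, and its inverse is of class $W^{1,2}$ by~(\ref{eq:energy}). By Lemma~\ref{lem:basic}c) the dilatation of $f$ with respect to $g_N$ is bounded independently of~$N$. Therefore $F=H\circ f\circ H^{-1}$ is quasiconformal, by Theorem~\ref{thm:facts}a). It remains to find the correct bound for its dilatation.

\subsection{The conformal metric}

In a chart of~$X$, put $u=\Phi\circ\psi\co\Omega\to\ell^2$. The coordinates of $u$ are of class $W^{1,2}$, and $Du$ is defined coordinate by coordinate.

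\begin{lem}\label{lem:conformal}
$Du$ is conformal almost everywhere, and $\int_E|Du|^2=2A(\psi(E))$ for every Borel set $E\subset\Omega$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:facts}d), $\int_EJ(\Phi_M\circ\psi)=A_M(\psi(E))$ for each~$M$. Let $B\subset\Omega$ be a closed disk. By lower semicontinuity of energy and~(\ref{eq:energy}),
\[\int_B|D(\Phi_M\circ\psi)|^2\le\liminf_{N\to\infty}2A(\psi_N(B))\le2A(\psi(B)).\]
The last inequality holds because $A$ is a finite measure and $\psi_N(B)$ is eventually contained in any neighborhood of the compact set~$\psi(B)$. Letting $M\to\infty$ gives
\[\int_EJ(u)=A(\psi(E))\qquad\text{and}\qquad\int_B|Du|^2\le2\int_BJ(u).\]
Hence $|Du|^2=2J(u)$ almost everywhere.
\end{proof}

\begin{lem}\label{lem:nonzero}
$Du\ne0$ almost everywhere.
\end{lem}

\begin{proof}
Suppose that the set $Z=\{Du=0\}$ has a density point~$\zeta_0$. Let $v=\|u-u(\zeta_0)\|$, so that $v\in W^{1,2}$ and $|Dv|\le|Du|$. By Lemma~\ref{lem:conformal} and Theorem~\ref{thm:density} at the point $\psi(\zeta_0)$, there is a sequence of radii $\rho\to0$ with
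\[\int_{\{v\le3\rho\}}|Du|^2\le C\rho^2.\]
Limits below are taken along this sequence.

Let $t$ be the distance from $\zeta_0$ to $\{v\ge\rho\}$. Then $t\to0$, because $v$ is continuous and vanishes only at~$\zeta_0$. Let $B$ be the disk of radius $2t$ about~$\zeta_0$. The area of $B\setminus Z$ is $o(t^2)$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:L1}
\int_{B\cap\{v\le3\rho\}}|Du|=o(t\rho).
\end{equation}
By the Poincar\'e inequality, the mean oscillation of $\min(v,3\rho)$ on $B$ is $o(\rho)$. Since $v\le\rho$ on a quarter of~$B$, it follows that $v<2\rho$ on $B$ outside a set of area $o(t^2)$.

By this, (\ref{eq:L1}), and Fubini's theorem, there is a circle $\Gamma$ about~$\zeta_0$, of radius between $t$ and~$2t$, such that:
\begin{itemize}
\item the coordinates of $u$ are absolutely continuous on~$\Gamma$, with derivatives given by~$Du$;
\item $v<2\rho$ at some point of~$\Gamma$; and
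\item $\int_{\Gamma\cap\{v\le3\rho\}}|Du|=o(\rho)$.
\end{itemize}
Then $v$ cannot rise from $2\rho$ to $3\rho$ along~$\Gamma$, and so $\int_\Gamma|Du|=o(\rho)$. Let $B'$ be the closed disk bounded by~$\Gamma$. By Lemma~\ref{lem:basic}d) and Minkowski's inequality,
\[\diam u(B')\le C\bigg(\sum_k\Big(\int_\Gamma w_k|D(f^k\circ\psi)|\Big)^2\bigg)^{1/2}\le C\int_\Gamma|Du|=o(\rho).\]
But $B'$ contains both $\zeta_0$ and a point at which $v=\rho$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conformal}}

By Lemmas~\ref{lem:conformal} and~\ref{lem:nonzero}, assigning the length $\|Du(\xi)\|$ to a tangent vector $\xi$ defines a measurable conformal metric on~$X$. It is positive almost everywhere, and its total area is $A(S)$.

Let $u$ and $u'$ be the expressions of $\Phi$ in charts about a point and about its image. Lemma~\ref{lem:basic}b) gives $u'\circ F=\Lambda\circ u$. Since $F$ is quasiconformal, the chain rule applies, and almost everywhere
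\[e^{-\theta}\|Du(\xi)\|\le\|Du'(DF(\xi))\|\le e^\theta\|Du(\xi)\|\qquad\text{for all }\xi.\]
This proves~a), and hence that $K(F)\le e^{2\theta}$.

Finally, $\psi$ sends null sets to null sets by Theorem~\ref{thm:facts}d). Its Jacobian is non-zero almost everywhere because $J(u)$ is, so its inverse also sends null sets to null sets. This completes the proof of~b).\qed

\section{A dynamical application and an example}
\label{sec:applications}

\subsection{Passage to the limit}

\begin{thm}\label{thm:limit}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface, and let $Q_1\subset Q_2\subset\cdots$ be finite invariant sets. Suppose that $f$ is isotopic relative to each $Q_j$ to a pseudo-Anosov map with stretch factor~$\lambda_j$, and that $\log\lambda_j\to h(f)$. Then a sequence of topological conjugates of $f$ converges uniformly to a quasiconformal homeomorphism $F$ of a Riemann surface, with
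\[h(F)=h(f)=\tfrac12\log K(F).\]
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:conformal} with $\theta_i\to h(f)$ to obtain conjugacies $H_i\co S\to X_i$ and maps~$F_i$. If a hyperbolic surface of finite type has an irreducible $K$-quasiconformal self-map, then the lengths of its closed geodesics are bounded below in terms of $K$ and the topological type~\cite{Bers}. So for each $j$ the surfaces $X_i\setminus H_i(Q_j)$ have no short geodesics, uniformly in~$i$.

For $j=1$ they therefore lie in a compact subset of moduli space. After passing to a subsequence and composing the $H_i$ with maps whose dilatations tend to~$1$, it can be assumed that $X_i=X$ and $H_i(Q_1)$ are independent of~$i$. The $F_i$ are then uniformly quasiconformal self-maps of a fixed hyperbolic surface of finite type. A further subsequence converges uniformly on $X$ to a homeomorphism $F$ with $K(F)\le e^{2h(f)}$.

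Fix~$j$. The points of $H_i(Q_j)$ stay a definite distance apart. For otherwise two or more of them would be surrounded by an annulus of large modulus containing no marked points, and this would give a short geodesic. Along a subsequence, $H_i(Q_j)$ thus converges to an $F$-invariant set $Q_j'$ of the same cardinality. By uniform convergence, the isotopy class of $F$ relative to $Q_j'$ is conjugate to that of $f$ relative to~$Q_j$.

Pseudo-Anosov maps minimize entropy in their isotopy classes~\cite{FLP}, so $h(F)\ge\log\lambda_j$ for every~$j$. By Theorem~\ref{thm:lower},
\[h(f)\le h(F)\le\tfrac12\log K(F)\le h(f).\qedhere\]
\end{proof}

\subsection{Example: finite smoothness}

The following construction is modelled on the example in~\cite{Yomdin} of a $C^r$ map whose volume growth exceeds its entropy.

\begin{thm}\label{thm:example}
For each integer $r\ge1$ there is a $C^r$ diffeomorphism $f$ of the sphere with finite non-wandering set, and hence zero entropy, such that every quasiconformal map $F$ topologically conjugate to $f$ satisfies $\log K(F)\ge1/(2r+2)$.
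\end{thm}

\begin{proof}
Let $f_0$ be the time one map of a smooth gradient-like flow which has finitely many zeros and a saddle connection. Arrange that, in suitable coordinates, the connection is $[0,1]\times\{0\}$ and the flow near it is
\[\dot x=a(x),\qquad\dot y=b(x)y,\]
with $(a,b)=(x,-1)$ near $x=0$ and $(a,b)=(1-x,1)$ near $x=1$. Let $f=\beta\circ f_0$, where $\beta$ is a $C^r$ diffeomorphism close to the identity and supported in a very small neighborhood of $(\frac12,0)$, given near that point by
\[\beta(x,y)=\big(x,\ y+\veps t^{2r+2}\sin(1/t)\big),\qquad t=x-\tfrac12.\]
A Lyapunov function for the flow still decreases strictly along the non-constant orbits of~$f$, so the non-wandering set is finite.

For small $\delta>0$, let $\Gamma$ be the family of curves in $[0,\delta]\times[-\delta,\delta]$ which join its vertical sides. Let $\gamma\in\Gamma$ and let $n$ be large. Then $f^n(\gamma)$ contains an arc which runs over a fixed interval $0\le t\le t_0$ and stays within $Ce^{-n}$ of the graph of $\veps t^{2r+2}\sin(1/t)$. This arc passes alternately through the lines $y=0$ and $y=e^{-n}$ at least $N=ce^{n/(2r+2)}$ times.

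Apply $n-n_1$ further iterates, for a suitable constant~$n_1$. The points with $y=0$ are carried arbitrarily close to $(1,0)$, while those with $y=e^{-n}$ are carried a definite distance away from it. So $f^{2n-n_1}(\gamma)$ travels at least $N$ times between two fixed disjoint compact sets.

Now let $F=H\circ f\circ H^{-1}$ be quasiconformal. The family $H(\Gamma)$ joins opposite sides of a quadrilateral, and so has positive modulus. Each curve of its image under $F^{2n-n_1}$ has length at least $cN$ in a fixed smooth conformal metric, so the image has modulus at most $C/N^2$. Hence $K(F)^{2n}\ge cN^2$, with $c>0$ depending on $H$ but not on~$n$. Letting $n\to\infty$ gives the result.
\end{proof}

\end{document}
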